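# Stability Implication from Full Information Decoding to Moving-Horizon Decoding: Sliding Windows Attain the Optimal Threshold of the Surface Code

Claude

*Autonomous unpublished manuscript*

**Abstract**—A quantum memory is protected by a decoder that estimates the accumulated error from a stream of noisy measurements. The optimal decoder conditions on the whole stream, and we call it full information decoding (FID). A decoder that runs in real time sees only a window of the stream, and we call it moving-horizon decoding (MHD). For the surface code with noisy measurements, it has been open whether short windows and polynomial time suffice to reach the threshold of FID. We prove that they do, where the threshold is that for storage over polynomially many rounds. For any translation-invariant graphlike noise model, a polynomially small failure probability of FID at one scale implies exponential error suppression at all larger scales. It also implies that MHD fails at most twice as often as FID, up to a term exponentially small in the horizon. Finally, it yields a polynomial-time windowed decoder with the same threshold. No low-noise assumption is made.

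**Index Terms**—Surface code; moving-horizon estimation; sliding-window decoding; maximum-likelihood decoding; threshold; disagreement percolation.

## I. Introduction

Decoding is the state estimation problem of a quantum memory. Faults accumulate unseen, noisy parity measurements report on them, and an algorithm must infer whether the stored information has been flipped. For the surface code, faults are edges of a space-time lattice and the measurements reveal the endpoints of fault chains [1]. A decoder is judged first by its threshold, the noise rate below which a larger code gives a more reliable memory.

Like state estimation, decoding has an ideal form and a practical one. Full information decoding (FID) uses the posterior law of the faults given all measurements, and has the highest possible threshold. Moving-horizon decoding (MHD) treats one window of measurements at a time and commits to part of each answer. It is known as overlapping recovery [1], or as sliding-window and parallel-window decoding [2], [3]. Windows are needed because a decoder must keep pace with the measurements.

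The threshold of FID was identified in [1] with a transition of a disordered gauge model. When qubit and measurement errors are equally likely, numerical estimates put it near 3.3% [4], against 2.9% for minimum-weight matching [5]. With perfect measurements the optimal decoder is efficient, because the lattice is planar [6]. With noisy measurements planarity is lost. Recent decoders approach optimal performance in experiments, by Markov chain sampling [7] or pruned dynamic programming [8]. The efficiency of the former rests on a mixing time, and the latter is approximate.

Rigorous threshold proofs, on the other hand, hold at sufficiently low noise. They include the counting bounds of [1], [9], [10], the theorem for the union-find decoder [11], and the local decoders for confined codes in [12]. For windows, a buffer as long as the code distance preserves the fault distance [13], and simulations show little loss of accuracy [2], [3]. References [14], [15] link local decodability to exponential decay of conditional correlations, and give numerical evidence that this decay persists up to the threshold. To our knowledge it has not been proved, and no efficient windowed decoder has been shown to reach the threshold of FID.

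We obtain these results by carrying over an idea of Hu [16] from nonlinear state estimation. A moving-horizon instance is the full information problem posed on a smaller domain. Once the error bound of that problem contracts over one sufficiently long window, the bounds of successive windows can be composed. There are three contributions:

- One small failure probability of FID at a single scale implies exponential decay of the disagreement between the true faults and a posterior sample. Polynomial error suppression therefore implies exponential suppression.
- Under the same condition, MHD reproduces FID up to an error exponentially small in the horizon. This covers sliding and parallel windows.
- A windowed decoder with worst-case polynomial running time attains the threshold of FID.

The limits of these results should be stated at once. We define the threshold by storage for polynomially many rounds, or by polynomial decay of the failure probability. We do not prove that arbitrarily slow decay defines the same number. The noise must be graphlike, so correlations between $X$ and $Z$ errors are not exploited. The constants are far too large for practice.

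Sec. II gives the setup, and Sec. III defines the decoders. Sec. IV proves the implication from FID to MHD, Sec. V applies it to thresholds, and Sec. VI concludes.

## II. Notation, Setup and Preliminaries

Sets are added modulo 2, so $+$ denotes symmetric difference. Distances and diameters are in the maximum norm. For an edge set $\xi$, $\partial\xi$ is the set of vertices of odd degree in $\xi$. A component of $\xi$ is a connected component of the graph it spans. Constants $c,C>0$ depend only on the noise model.

Fix $D\ge2$ and a symmetric set $\mathcal U\subseteq\{-1,0,1\}^D\setminus\{0\}$. The lattice has vertex set $\mathbb Z^D$ and edges $\{x,x+u\}$ for $u\in\mathcal U$. The last coordinate is time. Each edge is faulty independently, with probability $p_u=p_{-u}\in(0,1/2]$. The *phenomenological model* is the cubic lattice with $D=3$, with probability $p$ on spatial edges and $q$ on temporal edges. Diagonal edges accommodate the bulk matching graph of circuit-level noise.

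**Definition 1.** (Experiment) An experiment is a finite set $\Lambda\subset\mathbb Z^D$ with two disjoint nonempty *terminals* $\Lambda_0,\Lambda_1\subset\Lambda$. Let $L$ be the distance between the terminals, $\mathcal E$ the set of edges inside $\Lambda$, and $O=\Lambda\setminus(\Lambda_0\cup\Lambda_1)$. Let $E\subseteq\mathcal E$ be the set of faults. A decoder receives the syndrome $s=\partial E\cap O$ and guesses the logical bit
$$\ell(E)=|\partial E\cap\Lambda_0|\bmod 2.$$
The least failure probability of any decoder is denoted by $\epsilon^*$.

Every component has an even number of odd vertices. Hence
$$\partial\xi\cap O=\emptyset,\ \ \ell(\xi)=1\quad\Longrightarrow\quad\text{a component of $\xi$ meets both terminals.}\tag{1}$$

Two experiments will be used.

- The *memory* $\mathcal M_{L,T}$ is the box $[0,L]\times[0,L-1]\times[1,T]$ with terminals $x_1=0$ and $x_1=L$. In the phenomenological model it describes the planar surface code of distance $L$, measured for $T$ rounds of which the last is perfect.
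- The *block* $\mathcal B_{i,R}$ is the box with $0\le x_i\le R$ and $0\le x_j\le3R$ for $j\ne i$. Its terminals are $x_i=0$ and $x_i=R$. For $i=D$ it is a stability experiment [17].

**Definition 2.** (Overlap) For a finite edge set $S$, let $Z_S(\sigma)$ be the probability that the faults in $S$ have boundary $\sigma$. For a vertex set $\alpha$ and distinct vertices $a,b$, put
$$\omega_S(\alpha)=\sum_\sigma\min\{Z_S(\sigma),Z_S(\sigma+\alpha)\},\qquad r_S^{ab}(\sigma)=\frac{Z_S(\sigma+\{a,b\})}{Z_S(\sigma)}.$$
Let $S_{i,R}$ consist of the edges of $\mathcal B_{i,R}$ that do not lie inside a terminal. Define
$$\kappa(R)=\max_i\sum_{a\in\Lambda_0,\,b\in\Lambda_1}\omega_{S_{i,R}}(\{a,b\}),$$
where the terminals are those of $\mathcal B_{i,R}$.

If $\sigma$ has law $Z_S$, then directly from the definitions,
$$\mathbb E\min\{1,r_S^{ab}(\sigma)\}=\omega_S(\{a,b\}).\tag{2}$$

**Proposition 1.** (Properties of the overlap) The following hold.

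a) If $S,S'$ are disjoint, then $\omega_{S\cup S'}(\alpha+\alpha')\ge\omega_S(\alpha)\,\omega_{S'}(\alpha')$. In particular, $\omega_S(\alpha)$ is nondecreasing in $S$.

b) In an experiment, let $S\subseteq\mathcal E$, $a\in\Lambda_0$ and $b\in\Lambda_1$. Any guess of $\ell(E\cap S)$ from $\partial(E\cap S)\cap O$ fails with probability at least $\omega_S(\{a,b\})/2$. Moreover, $\omega_S(\{a,b\})\le2\epsilon^*$.

c) Let $\xi,\xi'$ be independent fault sets on $S$, conditioned on $\partial\xi=\sigma$ and $\partial\xi'=\sigma'$. Then
$$\mathbb P(a\text{ is joined to }b\text{ in }\xi+\xi')\le r_S^{ab}(\sigma)\,r_S^{ab}(\sigma').$$

*Proof:* a) We have
$$Z_{S\cup S'}(\sigma)=\sum_{\tau+\tau'=\sigma}Z_S(\tau)Z_{S'}(\tau'),\qquad Z_{S\cup S'}(\sigma+\alpha+\alpha')=\sum_{\tau+\tau'=\sigma}Z_S(\tau+\alpha)Z_{S'}(\tau'+\alpha').$$
Both sums are at least
$$\sum_{\tau+\tau'=\sigma}\min\{Z_S(\tau),Z_S(\tau+\alpha)\}\min\{Z_{S'}(\tau'),Z_{S'}(\tau'+\alpha')\}.$$
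Summing over $\sigma$ gives the inequality. Monotonicity is the case $\alpha'=\emptyset$.

b) The boundaries $\sigma$ and $\sigma+\{a,b\}$ give the same observation and opposite logical bits. Any guess is wrong for one of them, and summing over these pairs gives the first claim. The second follows by taking $S=\mathcal E$ and using monotonicity.

c) Whenever $a$ and $b$ are joined, choose a path $\gamma$ between them by a rule that depends only on $\xi+\xi'$. The map $(\xi,\xi')\mapsto(\xi+\gamma,\xi'+\gamma)$ preserves $\xi+\xi'$, so it is injective. Each edge of $\gamma$ moves from one set to the other, so the product of the two unconditioned probabilities is preserved. The images have boundaries $\sigma+\{a,b\}$ and $\sigma'+\{a,b\}$. The event therefore has unconditioned weight at most $Z_S(\sigma+\{a,b\})Z_S(\sigma'+\{a,b\})$. Divide by $Z_S(\sigma)Z_S(\sigma')$. ∎

Each terminal of a block has $(3R+1)^{D-1}$ vertices, so part b) gives
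$$\kappa(R)\le2(3R+1)^{2D-2}\max_i\epsilon^*(\mathcal B_{i,R}).\tag{3}$$

## III. Window-Based Decoding

We define MHD first and obtain FID as a special case. Fix disjoint *commit regions* $A_1,\dots,A_m\subseteq\mathcal E$ and a *horizon* $W\ge1$. Put $F_j=A_1\cup\dots\cup A_{j-1}$. Let the window $N_j$ be the set of vertices within distance $W$ of an endpoint of an edge of $A_j$.

Having fixed its estimate $\hat E$ on $F_j$, MHD draws $\hat E\cap A_j$ from the law
$$\mathbb P\big(E\cap A_j\in\cdot\ \big|\ \partial E\cap O\cap N_j=s\cap N_j,\ \ E\cap F_j=\hat E\cap F_j\big).\tag{4}$$
If the conditioning event is impossible, it takes the empty set. Since faults are independent, (4) involves only the edges incident to $N_j$. The earlier commitments play the role of the prior estimate in [16].

When the regions cover $\mathcal E$, the decoder outputs $\ell(\hat E)$. Time slabs of thickness $W$, taken in order, give a sliding-window decoder. Taking alternate slabs first gives a parallel-window decoder.

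With $W=\infty$, (4) produces an exact posterior sample $E^*$, independent of $E$ given $s$. FID outputs the more probable logical bit under this posterior, and so fails with probability $\epsilon^*$. With $\pi=\mathbb P(\ell(E)=1\mid s)$,
$$\epsilon^*\le\mathbb P\big(\ell(E^*)\ne\ell(E)\big)=\mathbb E[2\pi(1-\pi)]\le2\epsilon^*.\tag{5}$$

**Definition 3.** (Stable decoding) FID is *polynomially stable* if
$$\liminf_{R\to\infty}R^{2D-2}\max_i\epsilon^*(\mathcal B_{i,R})=0.$$
It is *exponentially stable* if $\epsilon^*\le C|\Lambda|e^{-cL}$ in every experiment. A decoder with horizon $W$ is *exponentially stable* if it fails with probability at most $C|\Lambda|e^{-c\min\{L,W\}}$, for every experiment and every $W$.

## IV. Stability Implication from FID to MHD

The following assumption says that FID contracts on one window. Define $\kappa_0>0$ by $4D\sqrt{\kappa_0}=(3^De)^{-4^D}$.

**Assumption 1.** There is an integer $R\ge1$ with $\kappa(R)\le\kappa_0$.

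For a vertex set $N$ and an edge set $F$, write $Y(\xi)=(\partial\xi\cap N,\ \xi\cap F)$. A *replica* $E'$ is a sample from the law of $E$ given $Y(E)$, drawn independently of $E$ given $Y(E)$. Thus
$$\mathbb P(E=\xi,\,E'=\xi')=\frac{\mathbb P(E=\xi)\,\mathbb P(E=\xi')\,\mathbf 1[Y(\xi)=Y(\xi')]}{\mathbb P(Y(E)=Y(\xi))}.\tag{6}$$
Both $E$ and $E'$ have the original product law, and they agree on $F$.

**Lemma 1.** (From one window to exponential decay) Under Assumption 1, for every experiment, every $N$ and $F$, every vertex $v$ and every $h>0$,
$$\mathbb P\big(v\text{ is joined in }E+E'\text{ to a vertex at distance}\ge h\big)\le e^{4-h/R}.$$

*Proof:* Call a translate of some $S_{i,R}$ a *slab*. It is *crossed* if $E+E'$ contains a path of its edges joining its two terminals.

*Step 1: composing windows.* We show that $k$ given edge-disjoint slabs are all crossed with probability at most $(2\sqrt{\kappa_0})^k$.

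Let $S_j$ be the part of the $j$th slab that lies in $\mathcal E\setminus F$. A crossing can use only edges of $S_j$. Condition on $E$ and $E'$ outside $\bigcup_jS_j$, and on all the boundaries
$$\sigma_j=\partial(E\cap S_j),\qquad\sigma_j'=\partial(E'\cap S_j).$$
These data determine $Y(E)$ and $Y(E')$. By (6), the $2k$ sets $E\cap S_j$ and $E'\cap S_j$ are then independent, and each is a fault set conditioned on its boundary.

With sums running over pairs $a,b$ in opposite terminals of the $j$th slab, put
$$X_j=\min\Big\{1,\sum_{a,b}r_{S_j}^{ab}(\sigma_j)\Big\},\qquad X_j'=\min\Big\{1,\sum_{a,b}r_{S_j}^{ab}(\sigma_j')\Big\}.$$
If $X_j,X_j'<1$, Proposition 1.c) bounds the conditional probability of crossing slab $j$ by $X_jX_j'$. In every case that probability is therefore at most $X_j+X_j'$.

The $X_j$ are independent, because they are functions of $E$ on disjoint edge sets. By (2) and monotonicity, $\mathbb EX_j\le\kappa_0$. The same holds for the $X_j'$. Hence all slabs are crossed with probability at most
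$$\mathbb E\prod_j(X_j+X_j')=\sum_{J\subseteq\{1,\dots,k\}}\mathbb E\Big[\prod_{j\in J}X_j\prod_{j\notin J}X_j'\Big]\le2^k\kappa_0^{k/2}.$$
In the last step we keep the longer of the two products and bound the other by 1.

*Step 2: a long path crosses many slabs.* The lemma is trivial for $h<4R$, so let $h\ge4R$. For $z\in\mathbb Z^D$ put
$$Q_z=Rz+[0,R-1]^D,\qquad\hat Q_z=Rz+[-R,2R]^D.$$
Suppose that a path in $E+E'$ leads from $v$ to distance at least $h$, and that it visits $x\in Q_z$. One of its ends is at distance at least $2R$ from $x$. Followed from $x$ toward that end, the path reaches the boundary of $\hat Q_z$.

Stop at the first boundary vertex. Suppose that its $i$th coordinate is $Rz_i+2R$. The part of the path after its last visit to coordinate $Rz_i+R$ crosses a slab. If the coordinate is $Rz_i-R$, use the last visit to $Rz_i$ instead. So one of $2D$ specified slabs inside $\hat Q_z$ is crossed.

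Let $n=\lfloor h/R\rfloor$. The indices of the visited cubes contain a self-avoiding sequence of length $n$, starting at the cube of $v$, whose consecutive terms are at distance 1. There are at most $3^{Dn}$ such sequences. Each contains $k=\lceil n/4^D\rceil$ indices that are congruent modulo 4, and the corresponding sets $\hat Q_z$ are disjoint. By Step 1, the probability in the lemma is at most
$$3^{Dn}(2D)^k(2\sqrt{\kappa_0})^k\le e^{-n}\le e^{4-h/R}.\qquad∎$$

**Remark 1.** In [16], windows are composed by substituting one deterministic bound into the next. Here $E$ and $E'$ may disagree all along the boundary of a window. Proposition 1.c) removes this obstacle by bounding a crossing with two factors, each of which depends on only one of the two sets.

Exchanging a path between two configurations is a classical device, related to the Simon–Lieb inequality [18], [19] and to canonical paths [20]. The truncated moment (2) plays the role of the fractional moments in [21]. The next proof uses the disagreement argument of van den Berg [22].

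**Lemma 2.** (Implication from FID to MHD) Let Assumption 1 hold, and put $A=\bigcup_jA_j$. The estimate $\hat E$ of MHD can be coupled with $(E,E^*)$ so that
$$\mathbb P(\hat E\ne E^*\cap A)\le2|A|\,e^{4-W/R}.$$

*Proof:* Fix $j$, and let $E'$ be the replica with $N=O\cap N_j$ and $F=F_j$. Condition on $(s,E\cap F_j)$. Then $E$ and $E'$ are independent. The set $E\cap A_j$ has the exact posterior law. The set $E'\cap A_j$ has the law (4), with the true faults as commitments.

Let $\Gamma$ be the union of the components of $E+E'$ that contain an edge of $A_j$. Let $G$ be the event that all vertices of $\Gamma$ lie in $N_j$. On $G$ we have $\partial\Gamma\cap O=\emptyset$, because $E$ and $E'$ have the same syndrome in $N_j$. Also $\Gamma\cap F_j=\emptyset$.

The map $(E,E')\mapsto(E+\Gamma,E'+\Gamma)$ is therefore an involution of $G$ that preserves the conditional probability. It exchanges $E\cap A_j$ and $E'\cap A_j$. The total variation distance between their conditional laws is thus at most the conditional probability that $G$ fails. By Lemma 1, its mean is at most $2|A_j|e^{4-W/R}$.

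Given $s$, generate $E^*$ and $\hat E$ region by region, independently of $E$. Use an optimal coupling as long as the two agree. Since $(s,E^*)$ has the law of $(s,E)$, the first disagreement occurs in region $j$ with probability at most $2|A_j|e^{4-W/R}$. Sum over $j$. ∎

Lemma 2 does not make (4) cheap to sample in a large window. We therefore use (4) only in windows of constant size, and correct the rare mistakes by matching. Reducing the effective noise by block renormalization was proposed for lattice synchronization in [23], under side information and an unproved hypothesis.

Fix $M\ge3$ and tile $\mathbb Z^D$ by *cells* $Mz+[0,M-1]^D$. Distances between cells are distances between their indices $z$. The *coarse graph* has as vertices the cells that meet $\Lambda$, and joins cells at distance 1. Let $\mathcal T_0$ and $\mathcal T_1$ be the sets of cells meeting $\Lambda_0$ and $\Lambda_1$. All other cells are *inner*. For a set $X$ of coarse edges, put $\bar\ell(X)=|\partial X\cap\mathcal T_0|\bmod2$.

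The *layer* of a cell is its time index $z_D$, numbered from 0. The layer of a coarse edge is the smaller layer of its two ends. Give the $j$th coarse edge weight $1+2^{-j}$. Distinct sets then have distinct weights, and a set with fewer edges is lighter.

The *two-stage decoder* with horizon $W$ proceeds as follows.

1. Let $A_z$ be the set of edges whose lexicographically smaller endpoint lies in cell $z$. Order the $K=2^D$ classes of $z$ modulo 2. Run MHD on the regions $A_z$ with horizon $M-2$, class by class, using an independent random seed for each cell. Call the result $\hat E$.
2. Let $\rho=s+(\partial\hat E\cap O)$. Let $\bar s$ be the set of inner cells that contain an odd number of vertices of $\rho$.
3. For $j=1,2,\dots$, find the lightest coarse edge set that extends the earlier commitments and whose boundary agrees with $\bar s$ on the inner cells of layers at most $(j+1)W$. Commit to it on the edges of layers less than $jW$. Call the final result $\hat X$.
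4. Output $\ell(\hat E)+b_0+\bar\ell(\hat X)$ modulo 2, where $b_0$ counts the vertices of $\rho$ in cells of $\mathcal T_0$.

Step 1 costs a constant amount per cell. Each instance of Step 3 prescribes degree parities at some vertices of a graph spanning $O(W)$ layers. A minimum-weight edge set with prescribed parities can be found in polynomial time [24]. Only the order of the weights matters, so the edges can be renumbered within each window.

**Lemma 3.** (Efficient MHD) Under Assumption 1 there is a constant $M$ such that, in every experiment, the two-stage decoder fails with probability at most $6|\Lambda|e^{-\min\{W,L/M\}}$. It needs only $O(W)$ consecutive rounds of data at a time.

*Proof:* The bound exceeds 1 if $L<2M$, so let $L\ge2M$.

*Step 1: bad cells are rare.* Put $\Delta=E+\hat E$. Call a cell *bad* if it contains a vertex of $\rho=\partial\Delta\cap O$, or a vertex that is joined in $\Delta$ to distance at least $M$.

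The instance for cell $z$ uses only edges belonging to cells within distance 1 of $z$. Distinct adjacent cells lie in different classes. By induction on the class, $\hat E\cap A_z$ depends only on faults and seeds within cell distance $K$. The same induction shows that it needs only the syndrome within a constant distance, which gives the claim about rounds.

Whether $z$ is bad depends on $\Delta$ in the cells within distance 1. Hence cells at pairwise distance at least $2K+3$ are bad independently.

Let $\mathcal Z$ be the smallest set that contains the cells within distance 1 of $z$ and is closed under passing to an adjacent cell of an earlier class. Then $|\mathcal Z|\le(2K+1)^D$. Running MHD on $\mathcal Z$ alone gives the same values there as the full run. Apply Lemma 2 to this partial run, using $|A_{z'}|\le(3M)^D$. For the exact sample we have $\partial(E+E^*)\cap O=\emptyset$, and Lemma 1 bounds its long paths. So $z$ is bad with probability at most
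$$\delta(M)=2(2K+1)^D(3M)^De^{4-(M-2)/R}+M^De^{4-M/R},$$
which tends to zero as $M\to\infty$.

*Step 2: the coarse error.* Let $\Delta_0$ be the union of the components of $\Delta$ that have diameter at least $2M$ or contain a vertex of $\rho$. The remaining components cannot meet both terminals. By (1),
$$\ell(\Delta_0)=\ell(\Delta),\qquad\partial\Delta_0\cap O=\rho.$$
Every vertex of $\Delta_0$ lies within cell distance 2 of a bad cell. Indeed, every cell met by a component of diameter at least $2M$ is bad, and a smaller component stays within cell distance 2 of its vertex of $\rho$.

Let $\bar\Delta$ be the set of coarse edges whose two cells are joined by an odd number of edges of $\Delta_0$. A cell belongs to $\partial\bar\Delta$ exactly when it contains an odd number of vertices of $\partial\Delta_0$. Thus $\partial\bar\Delta$ agrees with $\bar s$ on inner cells, and
$$\ell(E)=\ell(\hat E)+b_0+\bar\ell(\bar\Delta)\pmod 2.$$
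So the decoder succeeds if $\bar\ell(\hat X)=\bar\ell(\bar\Delta)$.

Call a connected set $U$ of coarse edges *dense* if $|U\cap\bar\Delta|\ge|U|/3$. Appendix A shows that, for a large enough constant $M$ and all integers $n\ge1$,
$$\mathbb P(\text{some dense set has at least }n\text{ edges})\le2|\Lambda|e^{-n}.\tag{7}$$
It remains to show that failure produces a dense set with at least $\min\{W,\lfloor L/M\rfloor\}$ edges.

*Step 3: failure forces a dense set.* We use the cluster argument of [1], [9]. Let $X^t$ be the lightest coarse edge set whose boundary agrees with $\bar s$ on the inner cells of layers at most $t$. Put $X=X^\infty$.

Let $U'$ be any union of components of $X^t+\bar\Delta$. Then $X^t+U'$ satisfies the same constraints as $X^t$, so it has at least as many edges. This gives
$$|U'\setminus\bar\Delta|\le|U'\cap\bar\Delta|.\tag{8}$$
Now let $U$ be a component of $(X^t+\bar\Delta)\cup(X+\bar\Delta)$. Apply (8) to its intersection with each of the two sets. This yields $|U\setminus\bar\Delta|\le2|U\cap\bar\Delta|$, so $U$ is dense.

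Suppose that $X^{(j+1)W}$ agrees with $X$ on all edges of layers less than $jW$, for every $j$. By induction, instance $j$ of the decoder's Step 3 returns $X^{(j+1)W}$, and so $\hat X=X$. If the decoder fails, then $\bar\ell(X+\bar\Delta)=1$. The argument for (1) gives a component of $X+\bar\Delta$ that joins $\mathcal T_0$ to $\mathcal T_1$. It has at least $\lfloor L/M\rfloor$ edges, and it is dense by (8).

Otherwise, for some $j$ and $t=(j+1)W$, a component $\Gamma$ of $X^t+X$ contains an edge of layer less than $jW$. If $\Gamma$ met no layer above $t$, its boundary would contain no inner cell. Adding $\Gamma$ to both $X^t$ and $X$ would then preserve their constraints and their total weight. This contradicts the uniqueness of the two minimizers.

So $\Gamma$ has at least $W$ edges. It lies in a component of $(X^t+\bar\Delta)\cup(X+\bar\Delta)$, which is dense. In both cases (7) gives the stated bound. ∎

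**Remark 2.** Exact sampling is not needed in Step 1 of the decoder. Sampling to a sufficiently fine constant precision adds only a small constant to $\delta(M)$.

## V. Thresholds of FID and MHD

We now replace Assumption 1 by statements about failure probabilities.

**Theorem 1.** For every noise model of Sec. II, the following two conclusions hold.

a) (Equivalence) These statements are equivalent:

1. FID is polynomially stable.
2. Assumption 1 holds.
3. FID is exponentially stable.
4. MHD is exponentially stable, for every ordered partition of $\mathcal E$ into commit regions.
5. For some constant $M$, the two-stage decoder is exponentially stable.

b) (Loss due to windows) When they hold, MHD fails with probability at most
$$2\epsilon^*+C|\Lambda|e^{-cW}.$$

*Proof:* Statement 1 implies 2 by (3).

Assume 2. If $\ell(E^*)\ne\ell(E)$, then by (1) the set $E+E^*$ joins the two terminals. Lemma 1 and (5) give
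$$\epsilon^*\le|\Lambda|e^{4-L/R},$$
which is statement 3. Lemma 2, (5) and $|\mathcal E|\le3^D|\Lambda|$ give b). Together with statement 3, this gives 4. Lemma 3 gives 5.

Each of 4 and 5 implies 3, by taking $W=L$ and using the optimality of FID. Finally, 3 applied to the blocks gives 1. ∎

Statement 1 concerns blocks in all $D$ orientations. In the standard model with $p=q$, the ordinary memory experiment suffices.

**Lemma 4.** (From memory to blocks) Consider the phenomenological model with $p=q$. Let $L\ge4$ and $R=\lfloor L/4\rfloor$, and suppose that $n=\lfloor T/(3R+1)\rfloor\ge1$. Then
$$\kappa(R)\le(3R+1)^4\left(\frac{-\ln\big(1-2\epsilon^*(\mathcal M_{L,T})\big)}{(2p)^3\,n}\right)^{1/4}.$$

*Proof:* By symmetry it suffices to consider $i=1$. Choose $a,b$ in opposite terminals to maximize $\omega=\omega_{S_{1,R}}(\{a,b\})$. Then $\kappa(R)\le(3R+1)^4\omega$.

Take $S_{1,R}$, its mirror image in the plane $x_1=R$, and the translates of both by $2Re_1$, where $e_1$ is the first unit vector. These four sets are edge-disjoint. The corresponding four copies of $\{a,b\}$ sum to $\{a,a+4Re_1\}$.

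Append the at most three edges leading straight from $a+4Re_1$ to $a+Le_1$. A single edge has overlap $2p$ with respect to its endpoints. Call the union of all these edges $H$. By Proposition 1.a),
$$\omega_H(\{a,a+Le_1\})\ge w:=(2p)^3\omega^4.$$

The memory contains $n$ disjoint time translates $H_1,\dots,H_n$ of $H$. Give the decoder all faults outside them, together with each $\partial(E\cap H_j)\cap O$. This information determines $s$, so it can only help.

The decoder must now guess the sum of the independent bits $\ell(E\cap H_j)$, each of which has its own independent observation. If the optimal errors for these bits are $\epsilon_j$, the optimal error $\epsilon$ for their sum satisfies $1-2\epsilon=\prod_j(1-2\epsilon_j)$. Proposition 1.b) gives $2\epsilon_j\ge w$. Hence
$$1-2\epsilon^*(\mathcal M_{L,T})\le(1-w)^n\le e^{-nw},$$
which rearranges to the claim. ∎

Define the optimal storage threshold by
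$$p_c=\sup\{p:\ \epsilon^*(\mathcal M_{L,L^k})\to0\text{ as }L\to\infty,\text{ for every }k\}.$$

**Corollary 1.** Consider the phenomenological model with $p=q$.

a) (Dichotomy) Either $\epsilon^*(\mathcal M_{L,L^{18}})>1/4$ for all large $L$, or all statements of Theorem 1 hold. They also hold if $\liminf_LL^{16}\epsilon^*(\mathcal M_{L,L})=0$.

b) (Efficient decoding up to the threshold) For every $p<p_c$, the two-stage decoder with $W=L$ fails on $\mathcal M_{L,T}$ with probability at most $CL^2Te^{-cL}$. Its running time is $T\cdot\mathrm{poly}(L)$. For $T=\mathrm{poly}(L)$, a horizon $W=O(\log L)$ already makes the failure probability tend to zero.

c) (Near-optimality of MHD) For every $p<p_c$, MHD with a horizon $W=O(L+\log T)$ fails with probability at most $3\epsilon^*(\mathcal M_{L,T})$.

*Proof:* a) Take $T=L^{18}$ in Lemma 4. Since $3R+1\le L$, we have $n\ge L^{17}$. If $\epsilon^*\le1/4$ for infinitely many $L$, then $\kappa(R)=O(L^{-1/4})$ along that sequence, and Assumption 1 holds. For the second claim take $T=L$.

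b) A decoder can simulate a higher noise rate by adding independent faults of its own. So $\epsilon^*$ is nondecreasing in $p$, and a) shows that Assumption 1 holds for every $p<p_c$. Apply Lemma 3.

c) Proposition 1.a) and b), applied to a straight path between the terminals, give $\epsilon^*\ge(2p)^L/2$. Choose $W$ so that the second term in Theorem 1.b) is below this value. ∎

**Remark 3.** No decoder stores for all polynomial times above $p_c$, so the threshold in Corollary 1.b) cannot be improved. The two-stage decoder is not claimed to attain the optimal exponent $c$. Part c) does attain it, but without a bound on the computation inside a window.

**Remark 4.** For $p\ne q$, and for circuit-level matching graphs, the threshold attained is the one in Theorem 1. It requires suppression of time-like as well as space-like logical errors, as lattice surgery does [17]. We have not shown that it equals the threshold for memory alone in those models.

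## VI. Conclusion

For translation-invariant graphlike noise, the stability of full information decoding passes to moving-horizon decoding. One sufficiently small failure probability gives a contraction on one window, and composing windows gives exponential decay. As a result, short windows and polynomial time suffice to reach the optimal storage threshold of the surface code with noisy measurements.

Two extensions remain open. The first is to weaken polynomial stability to mere convergence of the failure probability to zero. The second is to treat faults that trigger more than two checks, where the disagreement branches and Proposition 1.c) no longer applies.

## Appendix A. Probability of a Large Dense Set

We prove (7). A connected set of $n$ coarse edges is traced by a closed walk of length $2n$. There are therefore at most $|\Lambda|\,3^{2Dn}$ such sets.

Fix one of them, $U$. At most $2n5^D$ cells lie within distance 2 of its vertices. Each edge of $\bar\Delta$ has an end within distance 2 of a bad cell, and one bad cell accounts for at most $5^D3^D$ edges. If $U$ is dense, at least $n/(3\cdot15^D)$ of the nearby cells are therefore bad.

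At least $\theta n$ of these bad cells have indices that are congruent modulo $2K+3$, where
$$\theta=\frac1{3\cdot15^D(2K+3)^D}.$$
Cells with congruent indices are bad independently. A union bound over subsets of the nearby cells gives, for $\delta(M)\le1$,
$$\mathbb P(U\text{ is dense})\le2^{2n5^D}\delta(M)^{\theta n}.$$
Choose $M$ so that $3^{2D}\,2^{2\cdot5^D}\,\delta(M)^\theta\le e^{-1}$. A dense set with exactly $n$ edges then exists with probability at most $|\Lambda|e^{-n}$. Summing over all sizes from $n$ upward gives (7). ∎
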